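\documentclass[12pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[left=30mm, right=30mm, top=20mm, bottom=20mm]{geometry}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rkintro}{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathcal{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\proj}{proj}
\numberwithin{equation}{section}

\begin{document}

\title{RGD-systems with prescribed commutation relations}
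\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a blueprint of commutation relations, of any Coxeter type and with arbitrary root groups, comes from an RGD-system precisely when it is Weyl-invariant. Over $\FF_2$ this removes the faithfulness hypothesis from a theorem of Bischof. We apply the result to prove the conjecture of Tits that a Moufang foundation of $2$-spherical type is integrable as soon as its rank $3$ restrictions are.
\end{abstract}

\maketitle

\section{Introduction}

RGD-systems, due to Tits \cite{Ti92}, are the group-theoretic counterpart of Moufang twin buildings. Such a system is a group with subgroups $U_\alpha$ indexed by the roots of a Coxeter system $(W,S)$. Its structure is governed by the commutation relations
\begin{equation}
[U_\alpha,U_\beta]\leq\langle U_\gamma\mid\gamma\in(\alpha,\beta)\rangle \tag{RGD1}
\end{equation}
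for prenilpotent pairs $\{\alpha,\beta\}$. We ask which relations of this shape actually occur.

For root groups of order $2$, Bischof \cite{Bi24a} encodes candidate relations in a \emph{commutator blueprint}, which defines a group $U_w$ of order $2^{\ell(w)}$ for each $w\in W$. He proves that a commutator blueprint is \emph{integrable}, i.e.\ comes from an RGD-system, if and only if it is \emph{Weyl-invariant} and \emph{faithful}. Weyl-invariance can be read off from the relations. Faithfulness asks that every $U_w$ embeds in the direct limit $U_+$ of these groups, and it has been the obstacle to applying the theorem.

We remove both the faithfulness hypothesis and the restriction to $\FF_2$. A \emph{blueprint} (Section~\ref{sec:blueprints}) prescribes the root groups, an extension $N$ of $W$ acting on them, the spherical Levi subgroups of rank at most $2$, and the groups generated by the root groups along minimal galleries. It is \emph{Weyl-invariant} if $N$ respects the latter groups. Our main result is the following (cf.\ Theorem~\ref{thm:RGD}).

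\begin{thmintro}\label{thm:A}
For a blueprint of arbitrary type and with arbitrary root groups, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item it is integrable;
\item it is Weyl-invariant.
\end{enumerate}
\end{thmintro}

\begin{corintro}\label{cor:B}
Every Weyl-invariant commutator blueprint over $\FF_2$ is faithful and integrable.
\end{corintro}

\begin{rkintro}
Corollary~\ref{cor:B} was known for universal Coxeter systems, where $U_+$ is a tree product \cite{Bi24a}, and for type $(4,4,4)$, where it is the main result of \cite{Bi25}. The latter paper asks for further types with this property, mentioning $(6,6,6)$. Our proof treats all types at once. It never analyses the direct limit directly: faithfulness is obtained last, from the existence of the RGD-system.
\end{rkintro}

\begin{rkintro}
Every RGD-system has a blueprint, so Theorem~\ref{thm:A} accounts for all of them. For larger root groups, the earlier constructions known to us concern particular relations, such as those of Kac--Moody groups and their forms, or the trivial relations of the right-angled examples in \cite{RR06}.
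\end{rkintro}

\subsection*{Consequences}

If $(W,S)$ is $2$-spherical, one would like to prescribe only the rank $2$ data. These form a \emph{Moufang foundation}, that is, a family of Moufang polygons glued along Moufang sets. Tits conjectured that a Moufang foundation is integrable if its spherical rank $3$ restrictions are \cite[Conjecture~2]{Ti92}. This is false as stated, and he corrected the conjecture by requiring all rank $3$ restrictions to be integrable (see \cite{Ti13} and the account in \cite[Introduction]{Bi23}). We prove the corrected conjecture.

\begin{thmintro}\label{thm:C}
A Moufang foundation of $2$-spherical type is integrable if and only if all of its rank $3$ restrictions are integrable.
\end{thmintro}

\begin{rkintro}
The closest earlier result is \cite[Theorem~A]{Bi23}, which covers the $3$-spherical types with at least $6$ chambers per panel. Other cases have been studied by classification, notably the locally finite ones in \cite{Mu99} and the simply laced ones in \cite{We14}. For infinite root groups, our construction uses the classification of Moufang polygons only through the generation property (R5) below. The finite case, which overlaps with \cite{Mu99}, is reduced to the infinite one by means of the list of finite Moufang polygons. Theorem~\ref{thm:C} asserts existence only, since uniqueness can fail over $\FF_2$ \cite{Bi25}.
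\end{rkintro}

\subsection*{Overview}

Sections~\ref{sec:prelim} and~\ref{sec:blueprints} contain notation and the basic properties of blueprints. In Section~\ref{sec:parabolics} we construct parabolic groups $P_J$ of rank at most $2$, and in Section~\ref{sec:action} we let them act on a common set. This plan follows \cite{Bi24a}, and the set is modelled on the chamber system used by Tits in \cite{Ti86} (cf.\ \cite[\S8.7]{AB08}). The two main steps are done differently. The rank $1$ Levi factor acts through an induced presentation of the unipotent radical, and the braid relations come from the fundamental group of a generalized polygon.

In Section~\ref{sec:2sph} we construct a blueprint from rank $2$ data by induction on the length of galleries. Shortening a gallery inside a rank $2$ residue is a device from the uniqueness theorems of \cite{MR95, AM97}. We apply it at both ends of the gallery and show that the two outcomes agree. Section~\ref{sec:foundations} deduces Theorem~\ref{thm:C}.

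\section{Preliminaries}\label{sec:prelim}

We write ${}^gx=gxg^{-1}$ and $U^*=U\setminus\{1\}$. Our general reference is \cite{AB08}.

\subsection*{Coxeter systems}

Let $(W,S)$ be a Coxeter system of finite rank, and let $m_{st}$ be the order of $st$. A set $J\subseteq S$ is \emph{spherical} if $W_J=\langle J\rangle$ is finite, and then $r_J$ is the longest element of $W_J$. We write $\Sph$ for the set of spherical subsets with at most two elements. The system is \emph{$2$-spherical} if all $m_{st}$ are finite.

Elements of $W$ are \emph{chambers}, cosets $wW_J$ are \emph{residues} of type $J$ and rank $|J|$, and residues of rank $1$ are \emph{panels}. Put $\ell(c,d)=\ell(c^{-1}d)$; distances between sets are minima. We write $(c',d')\preceq(c,d)$ if $\ell(c,d)=\ell(c,c')+\ell(c',d')+\ell(d',d)$.

\subsection*{Roots}

The set $\Phi$ of \emph{roots} consists of the $W$-translates of the sets $\alpha_s=\{w\mid\ell(sw)>\ell(w)\}$. The complement of $\alpha$ is the root $-\alpha$, the reflection exchanging the two is $r_\alpha$, and $\Phi_+$ is the set of roots containing $1$. Let
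\[ \Phi(c,d)=\{\alpha\in\Phi\mid c\in\alpha,\ d\notin\alpha\}. \]
A minimal gallery from $c$ to $d$ crosses each of these roots once, and so orders them. A pair $\{\alpha,\beta\}$ is \emph{prenilpotent} if it lies in some $\Phi(c,d)$. The intersection of all such $\Phi(c,d)$ is $[\alpha,\beta]$, and $(\alpha,\beta)=[\alpha,\beta]\setminus\{\alpha,\beta\}$.

A root $\alpha$ \emph{cuts} a residue $R$ if $\alpha$ and $-\alpha$ both meet $R$. These roots form the set $\Phi_R$, and $\Phi_J:=\Phi_{W_J}$. The panels cut by $\alpha$ form its \emph{wall}. Residues $R,Q$ are \emph{parallel} if $\Phi_R=\Phi_Q$. We use the following standard facts.

\begin{enumerate}[label=(C\arabic*)]
\item Roots and residues are convex. For a residue $R$ and a chamber $d$, there is a unique $p=\proj_Rd\in R$ with $\Phi(p,d)\cap\Phi_R=\emptyset$. For $c\in R$ we have $\Phi(c,d)=\Phi(c,p)\sqcup\Phi(p,d)$.
\item The sets $\proj_RQ$ and $\proj_QR$ are residues, cut precisely by the roots in $\Phi_R\cap\Phi_Q$. They consist of the chambers realizing $\ell(R,Q)$, and the projections are mutually inverse bijections between them.
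\item (\cite[Proposition~5.5]{De82}) Let $R,Q$ be parallel spherical residues of rank $r$. There are parallel residues $R=R_0,\dots,R_j=Q$ such that consecutive ones lie in a spherical residue of rank $r+1$, and such that for every $e\in R$ the chambers $e_i=\proj_{R_i}e$ lie on a minimal gallery in this order.
\end{enumerate}

\subsection*{Root group data}

Let $G$ be a group with subgroups $(U_\alpha)_{\alpha\in\Phi}$. Put $U_{\pm s}=U_{\pm\alpha_s}$ and $U_\pm=\langle U_{\pm\alpha}\mid\alpha\in\Phi_+\rangle$, and call $H=\bigcap_\alpha N_G(U_\alpha)$ the \emph{torus}. Then $G$ is an \emph{RGD-system} if the following hold:
\begin{itemize}[leftmargin=5em]
\item[(RGD0)] all $U_\alpha$ are non-trivial;
\item[(RGD1)] $[U_\alpha,U_\beta]\leq\langle U_\gamma\mid\gamma\in(\alpha,\beta)\rangle$ for prenilpotent pairs with $\alpha\neq\beta$;
\item[(RGD2)] for $u\in U_s^*$ there is $m(u)=u'uu''$ with $u',u''\in U_{-s}$ and ${}^{m(u)}U_\beta=U_{s\beta}$ for all $\beta$;
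\item[(RGD3)] $U_{-s}\not\leq U_+$ for all $s\in S$;
\item[(RGD4)] $G$ is generated by $H$ and the $U_\alpha$.
\end{itemize}
Facts (R1)--(R4) below are contained in \cite[Chapters~7 and~8]{AB08}.
\begin{enumerate}[label=(R\arabic*)]
\item The elements $u',u''$ are determined by the requirement that $m(u)$ exchanges $U_s$ and $U_{-s}$. By conjugation, $m(u)$ is defined for all roots. The \emph{monomial subgroup} $N$, generated by $H$ and the $m(u)$, satisfies $N/H\cong W$.
\item The group $U(c,d)=\langle U_\alpha\mid\alpha\in\Phi(c,d)\rangle$ is the product of its root groups in the order of any minimal gallery, with unique factorization.
\item The Bruhat decomposition holds. For lifts $\dot w\in N$ we have $G=\bigsqcup_wHU_+\dot wU_-$ and $HU_+\cap{}^{\dot w}U_-=U(1,w)$. The centre of $G$ lies in $H$.
\item If $H_0\leq H$ contains all $m(u)m(v)$ with $u,v\in U_s^*$, $s\in S$, and $G=H_0\langle U_\alpha\mid\alpha\in\Phi\rangle$, then $H_0=H$. For $J\subseteq S$, the group $\langle U_\alpha\mid\alpha\in\Phi_J\rangle$ and its product with $H$, the \emph{Levi subgroup}, are RGD-systems of type $(W_J,J)$.
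\item (\cite[Proposition~7, Lemma~18]{Ab96}, \cite{AVM99}) If $S=\{s,t\}$ is spherical and the root groups are infinite, then $U_+=\langle U_s,U_t\rangle$.
\end{enumerate}

The next lemma is well known (cf.\ \cite[(7.3)]{Ro89}). We recall the argument because our groups may have a centre.

\begin{lemma}\label{lem:braid}
If $s\neq t$ and $m=m_{st}<\infty$, then $m(u)$ and $m(v)$ satisfy the braid relation of length $m$ for all $u\in U_s^*$ and $v\in U_t^*$.
\end{lemma}
\begin{proof}
This is clear for $m=2$, so let $m\geq3$. Number the root groups of type $\{s,t\}$ cyclically, with $U_0=U_s$ and $U_{m-1}=U_t$. Let $x\in U_i^*$ and $y\in U_{i+m-1}^*$. Write ${}^xy=a_1\cdots a_{m-2}y$ with $a_j\in U_{i+j}$, and $m(x)=\kappa x\lambda$. Then $m(\kappa)=m(x)$.

As $\lambda$ commutes with $y$, the element $z={}^{m(x)}y\in U_{i+1}$ satisfies ${}^{\kappa^{-1}}z=a_1\cdots a_{m-2}y$. Hence $z=a_1$, and the pair $(x',y')=(z^{-1},\kappa^{-1})$ satisfies ${}^{x'}y'=a_2\cdots a_{m-2}y\,y'$.

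Iterating from $(x_0,y_0)=(u,v^{-1})$, we reach $x_{m-1}=v$. Put $A_i=m(x_i)$ and $A_{-1}=m(v)$. Then $m(y_i)=A_{i-1}^{-1}$, so $A_{i+1}={}^{A_i}A_{i-1}$. The equation $A_{m-1}=A_{-1}$ is the braid relation.
\end{proof}

\section{Blueprints}\label{sec:blueprints}

\begin{definition}
A \emph{frame} of type $(W,S)$ consists of:
\begin{enumerate}[label=(\alph*)]
\item an epimorphism of groups $\nu\colon N\to W$, for which we put $H=\ker\nu$ and $N_J=\nu^{-1}(W_J)$;
\item non-trivial groups $U_\alpha$, $\alpha\in\Phi$, and an action of $N$ on their disjoint union by isomorphisms $U_\alpha\to U_{\nu(n)\alpha}$, $x\mapsto{}^nx$;
\item for each $J\in\Sph$, an RGD-system $L_J$ of type $(W_J,J)$ with root groups $U_\alpha$, $\alpha\in\Phi_J$, torus $H$ and monomial subgroup $N_J$, which acts on these root groups as in (b). We require $L_I\leq L_J$ for $I\subseteq J$.
\end{enumerate}
\end{definition}

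\begin{convention}
The group $N$ acts on chambers and roots through $\nu$. Two groups generated by the same root groups (and possibly a subgroup of $N$) are called \emph{equal} if the identity on these generators extends to an isomorphism.
\end{convention}

Let $R$ be a residue of type $J\in\Sph$. Transporting $L_J$ by any $n\in\nu^{-1}(R)$ gives a group $L_R$, independent of $n$, generated by $nN_Jn^{-1}$ and the $U_\alpha$ with $\alpha\in\Phi_R$. For a panel $P\subseteq R$ in the wall of $\gamma$, the group $L_P$ is the subgroup of $L_R$ generated by $U_{\pm\gamma}$ and $N_\gamma:=\nu^{-1}\langle r_\gamma\rangle$. By (C3) it depends only on the wall, and we denote it by $L_\gamma$.

\begin{definition}
Fix a frame, and let $\mathcal D\subseteq W\times W$ be closed downwards under $\preceq$. A \emph{blueprint on $\mathcal D$} is a family of groups $U(c,d)$, $(c,d)\in\mathcal D$, each generated by subgroups $U_\alpha$, $\alpha\in\Phi(c,d)$, such that:
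\begin{enumerate}[label=(B\arabic*)]
\item if a minimal gallery from $c$ to $d$ crosses $\alpha_1,\dots,\alpha_k$, then the product map $U_{\alpha_1}\times\dots\times U_{\alpha_k}\to U(c,d)$ is bijective, and $[U_{\alpha_1},U_{\alpha_k}]\subseteq U_{\alpha_2}\cdots U_{\alpha_{k-1}}$ if $k\geq2$;
\item if $(c',d')\preceq(c,d)$, then the root groups indexed by $\Phi(c',d')$ generate $U(c',d')$ inside $U(c,d)$;
\item if $c,d$ lie in a spherical residue $R$ of rank at most $2$, then $U(c,d)$ is the corresponding subgroup of $L_R$.
\end{enumerate}
If $\mathcal D=W\times W$, we simply speak of a \emph{blueprint}.
\end{definition}

\begin{definition}
A blueprint on a $W$-invariant set is \emph{Weyl-invariant} if each $n\in N$ induces isomorphisms $U(c,d)\to U(nc,nd)$. A blueprint is \emph{faithful} if all $U(1,w)$ embed in $U_+:=\varinjlim_wU(1,w)$. It is \emph{integrable} if there is an RGD-system whose root groups, monomial subgroup, Levi subgroups $L_J$ and groups $U(c,d)$ are the given ones.
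\end{definition}

By (R1)--(R4) every RGD-system defines a blueprint, which is Weyl-invariant. This proves the implication (i)$\Rightarrow$(ii) of Theorem~\ref{thm:A}.

The axioms are preserved by the \emph{mirror symmetry} $(c,d,\alpha)\mapsto(d,c,-\alpha)$. By (B1) and (B2), deleting the first or the last root of a minimal gallery gives a normal subgroup of $U(c,d)$, with the deleted root group as a complement.

\begin{lemma}\label{lem:comm}
In a blueprint the following hold.
\begin{enumerate}[label=(\alph*)]
\item For distinct $\alpha,\beta\in\Phi(c,d)$ we have $[U_\alpha,U_\beta]\leq\langle U_\gamma\mid\gamma\in(\alpha,\beta)\rangle$ in $U(c,d)$.
\item If $R$ is a spherical residue, $c\in R$ and $p=\proj_Rd$, then $U(c,d)=U(c,p)\ltimes U(p,d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $D$ be the set of pairs $(c,d)$ with $\alpha,\beta\in\Phi(c,d)$. By convexity, any two members of $D$ are joined by a walk in $D$ that moves one entry to an adjacent chamber at each step. Consecutive pairs of the walk are comparable under $\preceq$. So it suffices to prove the claim for one member of $D$.

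We use induction on the least value of $\ell(c,d)$ on $D$. Take a pair realizing it. A minimal gallery for this pair starts and ends with $\alpha$ and $\beta$ in some order. Thus $\Theta_0=\Phi(c,d)\setminus\{\alpha,\beta\}$ is the set of roots crossed by a shorter gallery. It is therefore \emph{closed}, meaning that it contains $[\gamma,\delta]$ whenever it contains $\gamma$ and $\delta$, and the claim holds for pairs of roots in $\Theta_0$.

Let $\Theta\subseteq\Theta_0$ be closed and contained in some $\Phi(c,d)$. It follows that $U_\Theta=\langle U_\gamma\mid\gamma\in\Theta\rangle\leq U(c,d)$ is the product of its root groups in the order of any minimal gallery. Hence $U_\Theta\cap U(c',d')=U_{\Theta\cap\Phi(c',d')}$ for $(c',d')\preceq(c,d)$.

By (B1) we have $[U_\alpha,U_\beta]\leq U_{\Theta_0}$ for the initial pair. Now walk through $D$, replacing $\Theta$ by $\Theta\cap\Phi(c,d)$ at each step. The inclusion $[U_\alpha,U_\beta]\leq U_\Theta$ persists, and a suitable finite walk removes every root outside $[\alpha,\beta]$.

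(b) Let $\alpha\in\Phi(c,p)$, $\beta\in\Phi(p,d)$ and $\gamma\in(\alpha,\beta)$. As $R\subseteq\beta$, we have $\alpha\cap R\subseteq\gamma$. If $\gamma$ cut $R$, then $\gamma\cap R=\alpha\cap R$ by counting, and so $\gamma=\alpha$. Thus $\gamma\in\Phi(p,d)$, and (a) applies.
\end{proof}

\begin{lemma}\label{lem:wall}
Let $\{c,c'\}$ and $\{d,d'\}$ be panels in the wall of $\gamma$, with $c,d\in\gamma$. Consider a Weyl-invariant blueprint on the pairs at distance at most $\ell(c,d)+1$. Then $X:=U(c,d)$ equals $U(c',d')$. The actions on $X$ of $U_\gamma\leq U(c,d')$, of $U_{-\gamma}\leq U(c',d)$ and of $N_\gamma$ extend to an action of $L_\gamma$.
\end{lemma}
\begin{proof}
The groups $U(c,d)$ and $U(c',d')$ are generated by the same root groups in $U(c,d')$. By (C3), $X$ is generated by subgroups $U(c_{i-1},c_i)$, where $c_{i-1},c_i$ belong to two panels of the wall inside a spherical rank $2$ residue $R_i$. By (B2) and (B3), the three actions preserve this subgroup and agree there with conjugation in $L_{R_i}$. So the kernel of $U_\gamma*U_{-\gamma}*N_\gamma\to L_\gamma$ acts trivially on $X$.
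\end{proof}

\section{Construction of the parabolics}\label{sec:parabolics}

\begin{convention}
In this section and the next we fix a Weyl-invariant blueprint and put $B=H\ltimes U_+$. We do not assume faithfulness. For $(c,d)\preceq(1,w)$, we write $\bar U(c,d)$ for the image of $U(c,d)\leq U(1,w)$ in $U_+$. For $\alpha\in\Phi_+$, the maps $U_\alpha\to U(1,w)\to U_+$ agree for all $w\in-\alpha$, because $-\alpha$ is connected. We use the same letter for an element and its image.
\end{convention}

Let $J\in\Sph$, and put $U_J=U(1,r_J)$ and $U_{-J}=U(r_J,1)$. By Lemma~\ref{lem:comm}(b) there are compatible homomorphisms $U(1,w)\to U_J$ that fix the $U_\alpha$ with $\alpha\in\Phi_J$ and kill the others. They define a retraction $\rho_J\colon U_+\to U_J$. Hence
\[ U_+=U_J\ltimes V_J,\qquad V_J:=\ker\rho_J, \]
and $V_J$ is generated by the $U_J$-conjugates of the $U_\alpha$ with $\alpha\in\Phi_+\setminus\Phi_J$.

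\begin{proposition}\label{prop:rank1}
For $s\in S$, the action of $HU_s$ on $V_s$ extends to an action of $L_s$ in which $N_s$ acts on the $U_\alpha$, $\alpha\in\Phi_+\setminus\{\alpha_s\}$, as prescribed by the frame.
\end{proposition}
\begin{proof}
Put $B^-=HU_{-s}$ and fix $n\in N_s\setminus H$. Then $L_s=U_sB^-\sqcup nB^-$, with unique factorization in both parts. For $w\in\alpha_s$ we have $U(s,w)=U_{-s}\ltimes U(1,w)$. So $B^-$ acts on $U(1,w)$ and on $A=\varinjlim_{w\in\alpha_s}U(1,w)$. Call $w\in\alpha_s$ \emph{marginal} if $\{w,sw\}$ is a panel. In that case $L_s$ acts on $U(1,w)$ by Lemma~\ref{lem:wall}.

Take the free product of copies $g\otimes A$ of $A$, one for each $g\in L_s$. Let $V$ be its quotient by the relations
\begin{align}
gb\otimes x&=g\otimes{}^bx&&(b\in B^-),\label{eq:rel1}\\
g\otimes x&=1\otimes{}^gx&&(x\in U(1,w),\ w\text{ marginal}).\label{eq:rel2}
\end{align}
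Left multiplication on $g$ respects these relations, so $L_s$ acts on $V$. We show that $U_s\ltimes V\cong U_+$.

Let $w\in\alpha_s$. Define $\phi$ on $U(1,w)$ by $x\mapsto1\otimes x$. Define it on $U(1,sw)=U_s\ltimes{}^nU(1,w)$ by $u\mapsto u$ and ${}^nx\mapsto n\otimes x$. This is a homomorphism: for $u\in U_s$ and $b=n^{-1}un\in U_{-s}$, Weyl-invariance gives
\begin{equation}\label{eq:un}
{}^u({}^nx)={}^n({}^bx),
\end{equation}
while $un\otimes x=n\otimes{}^bx$ by \eqref{eq:rel1}. These maps respect the inclusions $U(1,w)\leq U(1,wt)$. This is clear unless $w$ is marginal and $wt=sw$, and then it follows from \eqref{eq:rel2}. We obtain $\phi\colon U_+\to U_s\ltimes V$.

Conversely, for $x\in U(1,w)$ with $w\in\alpha_s$, $u\in U_s$ and $b\in B^-$, put
\[ \psi(ub\otimes x)=u\,({}^bx)\,u^{-1},\qquad\psi(nb\otimes x)={}^n({}^bx)\in\bar U(s,sw). \]
This respects \eqref{eq:rel1}. It respects \eqref{eq:rel2} by the definition of the action in Lemma~\ref{lem:wall}. Thus $\psi\colon V\to V_s$ is a homomorphism. It is $H$-equivariant, and it is $U_s$-equivariant by \eqref{eq:un}. Its extension to $U_s\ltimes V$ is inverse to $\phi$, as one sees on generators. Hence $V\cong V_s$.

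Finally, $n$ sends $x=1\otimes x$ to $n\otimes x={}^nx$, and sends the latter to $1\otimes{}^{n^2}x$. This gives the last assertion, since every root in $\Phi_+\setminus\{\alpha_s\}$ lies in $\Phi(1,w)$ or $s\Phi(1,w)$ for some $w\in\alpha_s$.
\end{proof}

We put $P_\emptyset=B$ and $P_s=L_s\ltimes V_s\geq B$.

\begin{proposition}\label{prop:rank2}
Let $J=\{s,t\}\in\Sph$ with $s\neq t$. Then $L_J$ acts on $V_J$ in such a way that $P_J:=L_J\ltimes V_J$ contains $P_s$ and $P_t$ in the natural way.
\end{proposition}
\begin{proof}
We have $V_s=U(s,r_J)\ltimes V_J$. The groups $U_s$ and $N_s$, and hence $L_s$, act on $U(s,r_J)$ as they do in $L_J$. For $w\in\alpha_s$ and $p=\proj_{W_J}w$, Lemma~\ref{lem:comm}(b) gives $U(s,w)=U(s,p)\ltimes U(p,w)$. So $\rho_J$ is $B^-$-equivariant on $U(1,w)$, and the formulas for $\psi$ yield $\rho_J(g\otimes x)={}^g\rho_J(x)$. Therefore $V_J$ is $L_s$-invariant, and $P_s=Q_s\ltimes V_J$, where $Q_s=L_sU_J$ is the standard parabolic subgroup of $L_J$. The same holds for $t$.

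Thus $\hat L=Q_s*_{HU_J}Q_t$ acts on $V_J$. We must show that $K=\ker(\hat L\to L_J)$ acts trivially.

The group $K$ acts freely on the Bass--Serre tree of $\hat L$, and the quotient is the generalized polygon $\Gamma$ of $L_J$. So $K$ is the fundamental group of $\Gamma$. The edges of $\Gamma$ not opposite the base edge form a spanning tree. Each remaining edge closes up an apartment through the base edge, and $U_J$ is transitive on these apartments. The standard apartment is represented by an element $k\in K\cap\langle N_s,N_t\rangle$. Hence $K$ is generated by the elements $uku^{-1}$ with $u\in U_J$.

By Proposition~\ref{prop:rank1}, the group $\langle N_s,N_t\rangle$ acts on the $U_\alpha$, $\alpha\in\Phi_+\setminus\Phi_J$, through its image $N_J$. So $k$ centralizes all of them. Let $w$ be minimal in its coset $W_Jw$. The group $\bar U(r_J,r_Jw)$ is generated by such root groups, and it is normalized by $U_J$. It is therefore centralized by every $uku^{-1}$, and hence by $K$.

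Every $\alpha\in\Phi_+\setminus\Phi_J$ lies in $\Phi(v,vw)$ for some $v\in W_J$ and some minimal $w$. So the $\hat L$-translates of the groups $\bar U(r_J,r_Jw)$ generate $V_J$. As $K$ is normal in $\hat L$, it acts trivially on $V_J$.
\end{proof}

\section{An action of the groups $P_J$}\label{sec:action}

For $J\in\Sph$, let $\Omega_J$ be the quotient of $P_J\times N$ by the equivalence relation generated by
\begin{align*}
(px,n)&\sim(p,xn)&&(x\in N_J),\\
(py,n)&\sim(p,n)&&(y\in U_\alpha,\ \alpha\in\Phi_+\cup\Phi_J,\ \nu(n)\notin\alpha).
\end{align*}
The group $P_J$ acts on the left. For $I\subseteq J$ there is a natural $P_I$-equivariant map $\Omega_I\to\Omega_J$.

\begin{lemma}\label{lem:omega}
The map $\Omega_\emptyset\to\Omega_J$ is bijective.
\end{lemma}
\begin{proof}
The group $N_J$ permutes the $U_\alpha\leq P_J$, $\alpha\in\Phi_+\cup\Phi_J$, as in the frame. Choosing lifts $\dot w\in N$, we can therefore write
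\[ \Omega_J=\bigsqcup_wP_J/Y_w,\qquad Y_w=\langle U_\alpha\mid\alpha\in\Phi_+\cup\Phi_J,\ w\notin\alpha\rangle, \]
where $w$ runs over the minimal representatives of the cosets $W_Jw$. In particular $\Omega_\emptyset=\bigsqcup_{w\in W}B/\bar U(1,w)$.

For minimal $w$ we have $Y_w=U_{-J}\ltimes\bar U(1,w)$ with $\bar U(1,w)\leq V_J$. Indeed, this is the conjugate of $U_J\ltimes\bar U(r_J,r_Jw)$ by a lift of $r_J$. By (R3) for $L_J$, the $B$-orbits on $P_J/Y_w$ are represented by the points $\dot vY_w$ with $v\in W_J$, and these orbits are distinct. The stabilizer of $\dot vY_w$ in $B$ is
\[ (HU_J\cap{}^{\dot v}U_{-J})\,\bar U(v,vw)=U(1,v)\,\bar U(v,vw)=\bar U(1,vw). \]
This point is the image of the class of $(1,\dot v\dot w)$ in $\Omega_\emptyset$, which has the same stabilizer. So the $B$-orbits correspond bijectively, and each is mapped bijectively.
\end{proof}

\subsection*{The RGD-system}

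Let $G$ be the direct limit of the groups $P_J$, $J\in\Sph$. By Lemma~\ref{lem:omega} it acts on $\Omega_\emptyset$. The Coxeter presentation of $W$ shows that $N$ is the direct limit of the $N_J$, so there is a homomorphism $N\to G$.

\begin{theorem}\label{thm:RGD}
The group $G$ is an RGD-system which integrates the blueprint, and the blueprint is faithful.
\end{theorem}
\begin{proof}
Let $\omega$ be the class of $(1,1)$. Its stabilizer in $P_J$ is $U_{-J}$. The kernel of $P_J\to G$ is a normal subgroup contained in $U_{-J}$, so it also lies in $U_J$ and is trivial. For $n\in N$, the point $n\omega$ is the class of $(1,n)$. Hence $N$ embeds in $G$ as well.

We claim that $nxn^{-1}={}^nx$ in $G$ whenever $x\in U_\alpha$ and $\alpha,n\alpha\in\Phi_+$. This is clear for $n\in H$. Otherwise choose $s$ with $\ell(\nu(n)s)<\ell(\nu(n))$. Then $n\alpha_s\notin\Phi_+$, so $\alpha\neq\alpha_s$. The claim follows from Proposition~\ref{prop:rank1} and induction on $\ell(\nu(n))$.

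Consequently the maps $U_\alpha\to G$, $\alpha\in\Phi_+$, extend $N$-equivariantly to all roots, in agreement with the embeddings of the $L_J$. They are injective, because every root is conjugate to a simple one. This gives (RGD0) and (RGD2), and (RGD4) is clear. By Weyl-invariance the maps extend to homomorphisms $U(c,d)\to G$, so (RGD1) follows from Lemma~\ref{lem:comm}(a). Finally, $U_{-s}$ fixes $\omega$, whereas its stabilizer in $U_+$ is trivial. This gives (RGD3).

By (R4) the torus of $G$ is $H$, so the monomial subgroup is $N$. By (R2) and (B1), the maps $U(c,d)\to G$ are injective. Since $U(1,w)\to G$ factors through $U_+$, the blueprint is faithful.
\end{proof}

This completes the proof of Theorem~\ref{thm:A}.

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Let $\mathcal M$ be a Weyl-invariant commutator blueprint as in \cite[Section~3]{Bi24a}, with groups $U_w$ and axioms (CB1)--(CB3). Take $N=W$ and $U_\alpha=\langle u_\alpha\rangle$ of order $2$. For $J\neq\emptyset$ let $L_J$ be $SL_2(2)$, $SL_2(2)^2$, $SL_3(2)$, $Sp_4(2)$ or $G_2(2)$ according to the type of $J$, the last being oriented as in (CB2). These groups have trivial torus, so we have a frame.

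Let $U(c,d)$ be $U_{c^{-1}d}$ with each $u_\alpha$ renamed $u_{c\alpha}$. By (CB3) we have $|U_w|=2^{\ell(w)}$. So the relations attached to any one minimal gallery give a presentation of $U_w$ and a normal form, and (B1) holds. Axiom (B2) follows from (CB1) when the last step of a gallery is deleted, and from the Weyl-invariance of $\mathcal M$ when the first step is deleted. Axiom (B3) follows from (CB2) and (B2).

This blueprint is Weyl-invariant by construction. By Theorem~\ref{thm:RGD} it is faithful and is integrated by an RGD-system over $\FF_2$. By uniqueness of normal forms, the commutator blueprint of that system is $\mathcal M$.
\end{proof}

\section{Blueprints of $2$-spherical type}\label{sec:2sph}

\begin{theorem}\label{thm:extension}
Consider a frame of $2$-spherical type with infinite root groups. Suppose that for each spherical residue $T$ of rank $3$ there is a blueprint $U^T$ on $T\times T$. Then the frame carries a Weyl-invariant blueprint.
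\end{theorem}

\begin{convention}
In this section the hypotheses of Theorem~\ref{thm:extension} are in force, and $R,Q$ denote residues of rank $2$. For chambers $c,d$ in such a residue, $U(c,d)$ is always the group given by (B3). We write $p^\circ$ for the chamber opposite $p$ in $R$, and $q^\circ$ for the chamber opposite $q$ in $Q$.
\end{convention}

By (R5), the group $U(p^\circ,p)$ is generated by the two root groups $U(f,p)$, where $f$ is a neighbour of $p$ in $R$. We construct, by induction on $k\geq2$, a Weyl-invariant blueprint on the pairs at distance at most $k$ with the following two mirror-symmetric properties.
\begin{itemize}[leftmargin=3.5em]
\item[(E$_k$)] If $\ell(R,d)<k$ and $p=\proj_Rd$, then $U(p^\circ,p)$ acts on $U(p,d)$ so that the group ${}^RU(c,d):=U(c,p)\ltimes U(p,d)$, defined for $c\in R$, equals $U(c,d)$ whenever $\ell(c,d)\leq k$.
\item[(E$_k'$)] If $\ell(c,Q)<k$ and $q=\proj_Qc$, then $U(q,q^\circ)$ acts on $U(c,q)$ so that the group $U^Q(c,d):=U(c,q)\rtimes U(q,d)$, defined for $d\in Q$, equals $U(c,d)$ whenever $\ell(c,d)\leq k$.
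\end{itemize}
For $k=2$ the blueprint is given by (B3). The groups $U(c,d)$ are then direct products of root groups, and the trivial actions will do.

Assume now that stage $k$ has been reached. The action in (E$_k$) is determined by the groups $U(f,d)$ for the two neighbours $f$ of $p$ in $R$. In particular it is unique and compatible with $N$. Moreover:
\begin{itemize}[leftmargin=3.5em]
\item[$(*)$] if, inside some group, the relevant root groups generate $U(p^\circ,p)$ and both groups $U(f,d)$, then $U(p^\circ,p)$ normalizes $U(p,d)$ there and acts as in (E$_k$).
\end{itemize}
A first consequence is that $U^T(c,d)=U(c,d)$ for $c,d\in T$ with $\ell(c,d)\leq k$. This follows by induction on $\ell(c,d)$, applying $(*)$ to the residue that contains the first two steps of a minimal gallery.

\begin{lemma}\label{lem:parallel}
If $R$ and $Q$ are parallel and $\ell(R,Q)<k$, then ${}^RU(c,d)=U^Q(c,d)$ for all $c\in R$ and $d\in Q$.
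\end{lemma}
\begin{proof}
Take $R=R_0,\dots,R_j=Q$ and the notation $e_i$ from (C3). Let $T_i$ be a spherical rank $3$ residue containing $R_{i-1}$ and $R_i$. Put $p=\proj_Rd$, so that $p_j=d$ and $c_j=\proj_Qc$.

For adjacent $e,f\in R$, the groups $U(e,e_j)$ and $U(f,f_j)$ coincide inside $U(e,f_j)$. So $X=U(e,e_j)$ and its subgroups $X_i=U(e_{i-1},e_i)$ do not depend on $e$, and the $X_i$ generate $X$. Similarly $U(p_{i-1}^\circ,p_{i-1})$ and $U(p_i^\circ,p_i)$ coincide inside $U^{T_i}(p_{i-1}^\circ,p_i)$. Hence $U(c,p)=U(c_j,d)$. It remains to compare the two actions of this group on $X$.

Let $f$ be a neighbour of $p$ in $R$. As $(f_{i-1},p_i)\preceq(f,d)$, the root group $U(f,p)$ acts on $X_i$ as it does in $U^{T_i}(f_{i-1},p_i)$. By (R5), all of $U(p^\circ,p)$ preserves $X_i$ and acts as in $U^{T_i}(p_{i-1}^\circ,p_i)$. Thus in ${}^RU(c,d)$ the group $U(c,p)$ acts on $X_i$ as in $U^{T_i}(c_{i-1},p_i)$. By mirror symmetry the same is true in $U^Q(c,d)$.
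\end{proof}

The next proposition is the main step.

\begin{proposition}\label{prop:key}
Suppose that $R$ and $Q$ are not parallel and that $\ell(R,Q)\leq k-2$. Then there is a group $M$ containing the $U_\alpha$ with $\alpha\in\bigcup_{c\in R,\,d\in Q}\Phi(c,d)$ such that the subgroups $M(c,d)=\langle U_\alpha\mid\alpha\in\Phi(c,d)\rangle$ satisfy
\[ M(c,d)={}^RU(c,d)\ \text{ if }\ell(R,d)<k,\qquad M(c,d)=U^Q(c,d)\ \text{ if }\ell(c,Q)<k. \]
Moreover, $M$ contains $U(p^\circ,p)$ for each $p\in\proj_RQ$.
\end{proposition}
\begin{proof}
Call $(c,d)\in R\times Q$ \emph{short} if $\ell(c,\proj_Rd)\leq1$ and $\ell(\proj_Qc,d)\leq1$. We construct $M$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $p\in\proj_RQ$, the group $U(p^\circ,p)$ lies in $M$ and meets trivially the subgroup generated by the $U_\alpha\leq M$ with $\alpha\notin\Phi_R$. The mirror statement holds for $Q$.
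\item $M(c,d)=U(c,d)$ for all short pairs.
\end{enumerate}

These suffice. We first get $M(c,d)=U(c,d)$ for $\ell(c,d)\leq k$, by induction on $\ell(c,d)$. Indeed, if the pair is not short, we may assume by symmetry that $\ell(c,p)\geq2$ for $p=\proj_Rd$. Then $M(f,d)=U(f,d)$ for both neighbours $f$ of $p$ in $R$, so $(*)$ and (i) give $M(c,d)={}^RU(c,d)=U(c,d)$. One more application of $(*)$ and (i), and of their mirror images, gives the proposition.

We begin the construction with an observation. Let $p\in\proj_RQ$, $q=\proj_Qp$ and $X=U(p,q)$. Let $f$ be a neighbour of $p$ in $R$ with $\proj_Qf=q$, and put $A=U(f,p)$. Then in the group $U^Q(f,q^\circ)=(A\ltimes X)\rtimes U(q,q^\circ)$,
\begin{equation}\label{eq:obs}
X\text{ is normal and }[A,U(q,q^\circ)]\leq X.
\end{equation}
By (R5) it suffices to check this for the root groups $U(q,g)$, where $g$ is a neighbour of $q$ in $Q$. There it follows from (B1) for $U(f,g)$, which is defined because $\ell(f,g)\leq k$.

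By (C2), the residues $R$ and $Q$ are cut by at most one common wall.

\medskip
\noindent\emph{Case 1: there is no common wall.} Here $p$ and $q$ are unique. Put $Z=U^Q(p,q^\circ)=X\rtimes U(q,q^\circ)$. By \eqref{eq:obs}, both root groups $U(f,p)$ act on $Z$, preserving $X$ and acting trivially on $Z/X$. So their free product $F$ acts on $Z$ and preserves the two subgroups $U(p,g)$. On each of these, $F$ acts through $U(p^\circ,p)$, by (E$_k$) for the pair $(R,g)$. The two subgroups generate $Z$, so $U(p^\circ,p)$ acts on $Z$. The group $M=U(p^\circ,p)\ltimes Z$ satisfies (i) and (ii).

\medskip
\noindent\emph{Case 2: there is one common wall, that of $\gamma$.} Write $\proj_RQ=\{p,p'\}$ and $\proj_QR=\{q,q'\}$ with $p,q\in\gamma$. Let $f$ be the neighbour of $p$ in $R$ other than $p'$, and let $g$ be the neighbour of $q$ in $Q$ other than $q'$. Put $f'=r_\gamma f$ and $g'=r_\gamma g$.

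The group $L=L_\gamma$ acts on $X$ by Lemma~\ref{lem:wall}. It also acts on the groups
\[ V_R=U(p^\circ,p')\leq L_R\qquad\text{and}\qquad V_Q=U(q',q^\circ)\leq L_Q. \]
We have $U(p^\circ,p)=U_{-\gamma}\ltimes V_R$ and $U(q,q^\circ)=U_\gamma\ltimes V_Q$.

Let $\PP=L/HU_\gamma$, with base point $\infty$, and put $0=n\infty$ for some $n\in N_\gamma\setminus H$. The group $L$ is $2$-transitive on $\PP$. For $x\in\PP$, the corresponding conjugate $U_x$ of $U_\infty=U_\gamma$ is simply transitive on $\PP\setminus\{x\}$. The root groups
\[ A_\infty=U(f,p)\leq V_R\qquad\text{and}\qquad B_\infty=U(q',g')\leq V_Q \]
are normalized by $H$ and centralized by $U_\infty$. So they have well-defined translates $A_x$ and $B_x$ for $x\in\PP$, and $B_0=U(q,g)$. By (R5) and conjugation in $L$, for every $x\in\PP$ the groups $A_y$ with $y\neq x$ generate $V_R$, and the groups $B_y$ with $y\neq x$ generate $V_Q$.

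\smallskip
\noindent\emph{Step 1: For every finite $E\subseteq\PP$, the groups $B_y$ with $y\notin E$ generate $V_Q$.} Let $x\in E$ and $b\in B_x$. Write $b$ as a product of elements of groups $B_{y_i}$ with $y_i\neq x$. As $U_x$ is infinite, some $u\in U_x$ moves all $y_i$ out of $E$. Now use $b={}^ub$.

\smallskip
\noindent\emph{Step 2: $L$ acts on $Z:=X\rtimes V_Q\leq U^Q(p,q^\circ)$.} The action $\theta\colon V_Q\to\Aut(X)$ is $HU_\gamma$-equivariant. On $B_0$ it is conjugation in $U(p,g)$. On $B_\infty$ it is conjugation in $U(p,g')$, which is defined as $\ell(p,g')\leq k$, and hence conjugation in the subgroup $U(p',g')$. The element $n$ maps $U(p',g')$ to $U(p,g)$. Since $L=HU_\gamma\cup HU_\gamma nU_\gamma$, we get $\theta({}^lb)=l\theta(b)l^{-1}$ for all $l\in L$ and $b\in B_\infty$. The $B_x$ generate $V_Q$, so $\theta$ is $L$-equivariant.

\smallskip
\noindent\emph{Step 3: Two families of actions.} By \eqref{eq:obs}, conjugation in $U^Q(f,q^\circ)$ gives a homomorphism $\psi_\infty\colon A_\infty\to\Aut(Z)$ whose image preserves $X$ and is trivial on $Z/X$. In that group $U_\gamma$ centralizes $A_\infty$, because $(f,p')\preceq(f,q')$. So $\psi_\infty$ is $HU_\gamma$-equivariant. Transport by $L$ gives homomorphisms $\psi_x\colon A_x\to\Aut(Z)$ for all $x\in\PP$.

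On the other hand, (E$_k$) for $(R,g)$ gives an action of $U_{-\gamma}\ltimes V_R$ on $U(p,g)=XB_0$. Here $U_{-\gamma}$ acts as in $U(p',g)$, that is, on $X$ as in Lemma~\ref{lem:wall} and trivially on $B_0$. This agrees with the action in Step~2. So the restriction $\chi_0\colon V_R\to\Aut(XB_0)$ is $HU_{-\gamma}$-equivariant. Transport by $L$ gives homomorphisms $\chi_y\colon V_R\to\Aut(XB_y)$ for all $y\in\PP$.

For $a\in A_\infty$, both $\psi_\infty(a)$ and $\chi_0(a)$ act on $XB_0$ by conjugation in $U(f,g)$. By $2$-transitivity,
\begin{equation}\label{eq:generic}
\psi_x(a)|_{XB_y}=\chi_y(a)\qquad\text{for all }x\neq y\text{ and }a\in A_x.
\end{equation}

\smallskip
\noindent\emph{Step 4: The group $M$.} Let $a_1\cdots a_r=1$ be a relation in $V_R$ with $a_i\in A_{x_i}$. By \eqref{eq:generic}, the automorphism $\psi_{x_1}(a_1)\cdots\psi_{x_r}(a_r)$ is trivial on $XB_y$ for every $y\notin\{x_1,\dots,x_r\}$. By Step~1 it is trivial on $Z$. Hence the $\psi_x$ extend to an $L$-equivariant action of $V_R$ on $Z$. Put
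\[ M=L\ltimes(V_R\ltimes Z). \]
Then $X$ is normal in $M$ and $M/X=L\ltimes(V_R\times V_Q)$, which gives (i). Every short pair lies below one of $(f,g)$, $(p',q)$, $(f',g')$ and $(p,q')$ with respect to $\preceq$. For the first two pairs, (ii) holds by construction. The other two follow by conjugating with $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
We pass from stage $k$ to stage $k+1$. Let $\ell(c,d)=k+1$. There are residues $R\ni c$ with $\ell(R,d)<k$ and $Q\ni d$ with $\ell(c,Q)<k$, for instance those containing the first and the last two steps of a minimal gallery. We claim that
\[ {}^RU(c,d)=U^Q(c,d) \]
for any such $R$ and $Q$. If they are parallel, this is Lemma~\ref{lem:parallel}. If not, then $\ell(R,Q)\leq k-2$. Indeed, otherwise $c\in\proj_RQ$ and $d\in\proj_QR$, and as these residues have rank at most $1$, we would get $\ell(c,d)\leq k$. So Proposition~\ref{prop:key} applies.

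The common value is therefore independent of both $R$ and $Q$, and we take it as $U(c,d)$. This definition is Weyl-invariant and satisfies (B3). Let $(c,c',\dots,d',d)$ be any minimal gallery. Computing with the residues of its first and last two steps, we see that $U(c',d)$ and $U(c,d')$ are normal subgroups of $U(c,d)$, complemented by the first and the last root group. This gives (B2) and the normal form. The commutator of these two root groups lies in $U(c',d)\cap U(c,d')=U(c',d')$, so (B1) holds.

It remains to prove (E$_{k+1}$), as (E$_{k+1}'$) is its mirror image. For $\ell(R,d)<k$ it holds by construction. Let $\ell(R,d)=k$ and $p=\proj_Rd$. Let $Q$ contain the last two steps of a minimal gallery from $p$ to $d$, so that $\ell(p,Q)\leq k-2$. The distinct chambers $\proj_Qp$ and $d$ both project to $p$, so $R$ and $Q$ are not parallel.

Take $M$ from Proposition~\ref{prop:key}. For both neighbours $f$ of $p$ in $R$ we have $\ell(f,Q)<k$, and so $M(f,d)=U^Q(f,d)=U(f,d)$. By (R5), the subgroup $U(p^\circ,p)$ of $M$ normalizes $U(p,d)$. This is the required action.
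\end{proof}

\section{Foundations}\label{sec:foundations}

In this section $(W,S)$ is $2$-spherical of rank at least $2$.

\begin{definition}
A \emph{Moufang foundation} consists of groups $U_{\pm s}$, $s\in S$, and for each two-element set $J\subseteq S$ an RGD-system $G_J$ of type $(W_J,J)$. Each $G_J$ is generated by its root groups and has $U_{\pm s}$ as root groups at $\pm\alpha_s$ for $s\in J$. We require that the subgroups $\langle U_s,U_{-s}\rangle$ of the various $G_J$ are equal modulo their centres.

An RGD-system $G$ of type $(W_K,K)$ \emph{integrates} the restriction to $K\subseteq S$ if its root groups at $\pm\alpha_s$, $s\in K$, can be identified with the $U_{\pm s}$ so that, for all two-element $J\subseteq K$, the subgroup $\langle U_{\pm s}\mid s\in J\rangle$ of $G$ equals $G_J$ modulo centres.
\end{definition}

By (R1), an equality modulo centres identifies all root groups, all groups $U(c,d)$ and the actions of the $m(u)$. The relation with the geometric formulation is recalled in Remark~\ref{rem:geometric}.

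\begin{proposition}\label{prop:amalgam}
Let $L_J$, $J\in\Sph$, be RGD-systems with infinite root groups and a common torus $H$, such that $L_I$ is the Levi subgroup of $L_J$ for $I\subseteq J$. Suppose that the associated foundation has integrable restrictions to all spherical three-element sets. Then the $L_J$ are the Levi subgroups of an RGD-system of type $(W,S)$ with torus $H$.
\end{proposition}
\begin{proof}
By Theorems~\ref{thm:extension} and~\ref{thm:A}, it suffices to construct a frame containing the $L_J$, together with blueprints $U^T$.

\smallskip
\noindent\emph{Step 1: The group $N$.} We argue as for the extended Coxeter groups of \cite{Ti66}. Fix $u_s\in U_s^*$ and put $n_s=m(u_s)$. Let $N_J$ be the monomial subgroup of $L_J$, and let $N=\varinjlim N_J$. By Lemma~\ref{lem:braid}, products along reduced words define elements $n_w\in N$ for $w\in W$, and $n_v\in N_J$ for $v\in W_J$.

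Let ${}^JW$ be the set of minimal representatives of the cosets $W_Jw$. The bijection
\[ N_J\times{}^JW\to H\times W,\qquad(hn_v,w)\mapsto(h,vw), \]
transports left multiplication to an action of $N_J$ on $H\times W$. These actions are compatible with the inclusions $N_I\leq N_J$, and $H$ acts freely. So $H$ embeds in $N$, as a normal subgroup with quotient $W$, and $N_J$ is the preimage of $W_J$.

\smallskip
\noindent\emph{Step 2: The root groups.} For a residue $R$ of type $J\in\Sph$, let $L_R$ consist of the symbols $n\otimes g$ with $n\in\nu^{-1}(R)$ and $g\in L_J$, subject to $nx\otimes g=n\otimes{}^xg$ for $x\in N_J$. This is a copy of $L_J$ with root groups $U^R_{n\alpha}=n\otimes U_\alpha$, and $N$ permutes these groups by left multiplication. For a panel $P\subseteq R$ cut by $\gamma$ we have $U_\gamma^P=U_\gamma^R$. We must show that these identifications have no monodromy along the wall of $\gamma$.

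The fixed set of $r_\gamma$ in the Davis complex is convex in a CAT(0) space \cite[Chapter~12]{Da08}, and hence simply connected. Its cells of dimension $i$ correspond to the spherical residues of rank $i+1$ cut by $\gamma$. So it suffices to consider the monodromy inside a spherical residue $T$ of rank $3$. Translating by $N$, we may assume that $T=W_K$.

Let $G_K$ integrate the restriction to $K$, and define $n'_w\in G_K$ from the same elements $u_s$. For $J\subseteq K$ with $|J|\leq2$, let $\phi_J$ be the identification of the root groups of $L_J$ with root groups of $G_K$. It carries the action of $n_s$ to that of $n'_s$. For $R=wW_J\subseteq T$ with $w$ minimal in $R$, map
\[ n_w\otimes u\longmapsto n'_w\,\phi_J(u)\,(n'_w)^{-1}. \]
For $v\in W_J$ we have $n_{wv}=n_wn_v$ and $n'_{wv}=n'_wn'_v$. So these maps agree with the ones for the panels of $R$. They identify all $U^R_\gamma$ with $R\subseteq T$ with one root group of $G_K$, and the monodromy is trivial.

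We thus obtain groups $U_\gamma$ and a frame. The subgroups $U(c,d)$ of $G_K$ form a blueprint on $W_K\times W_K$, and its translates are the required $U^T$.
\end{proof}

To apply this, we need to supply a foundation with a common torus.

\begin{lemma}\label{lem:torus}
Let $X_J$, $J\in\Sph$, be RGD-systems generated by their root groups, with tori $H_J$ and with homomorphisms $X_s\to X_J$, $s\in J$, that identify the root groups. Let $H$ be a group acting compatibly on the $X_J$ and preserving each root group. Let $\iota\colon H_J\to H$ be compatible $H$-equivariant homomorphisms such that $\iota(h)$ acts on $X_J$ as conjugation by $h$. Then the groups
\[ L_J=(X_J\rtimes H)/\{h^{-1}\iota(h)\mid h\in H_J\} \]
are RGD-systems with common torus $H$. Moreover $L_I\leq L_J$ for $I\subseteq J$, and $X_J\to L_J$ has central kernel.
\end{lemma}
\begin{proof}
The elements $h^{-1}\iota(h)$ centralize $X_J$ and are permuted by $H$, and they form a normal subgroup. This subgroup meets $H$ trivially and meets $X_J$ in the central subgroup $\ker\iota\leq H_J$. So the axioms are inherited, by (R3), and the torus is $H$ by (R4). The maps $L_I\to L_J$ are injective by the Bruhat decomposition.
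\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Necessity follows from (R4). For sufficiency, direct products reduce us to a connected diagram of rank at least $3$. A Moufang polygon with a finite panel is finite, by the classification in \cite{TW02}. So the root groups are all infinite or all finite.

\medskip
\noindent\emph{Case 1: infinite root groups.} For each three-element set $K$ choose $G_K$ integrating the restriction to $K$. For $J\in\Sph$ let $X_J$ be the Steinberg group of $G_J$, where $G_{\{s\}}$ means $\langle U_s,U_{-s}\rangle$. It is generated by the root groups, subject to the relations of the groups $U(c,d)$ and the relations describing how the words $m(u)=u'uu''$ act on the root groups. It is an RGD-system and a central extension of $G_J$, and it depends only on $G_J$ modulo its centre. So there are homomorphisms $X_s\to X_J\to G_K$ for $s\in J\subseteq K$. By (R4), the torus $H_J$ of $X_J$ is generated by the elements $m(u)m(v)$ with $u,v\in U_s^*$ and $s\in J$.

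Let $H$ be the group of all families of automorphisms of the groups $U_{\pm s}$, $s\in S$, that extend to every $X_J$. For $h\in H_J$ and $r\in S$, let $\iota(h)$ act on $U_{\pm r}$ by conjugation in $G_K$, for some $K\supseteq J\cup\{r\}$. For a generator $h=m(u)m(v)$ with $u,v\in U_s^*$, this is conjugation in $X_{\{s,r\}}$. Hence $\iota$ is independent of the choices, compatible in $J$, and $H$-equivariant. For such a generator, $\iota(h)$ extends to $X_{\{r,r'\}}$, because on $U_{\pm r}$ and $U_{\pm r'}$ it is induced by a torus element of $G_K$ for $K\supseteq\{s,r,r'\}$. Thus $\iota(H_J)\leq H$. Now Lemma~\ref{lem:torus} and Proposition~\ref{prop:amalgam} integrate the foundation.

\medskip
\noindent\emph{Case 2: finite root groups.} Here the rank $3$ hypothesis is not needed. We extend scalars and then descend; Galois descent is also the method of \cite{Mu99}.

By \cite{FS73} (see also \cite{TW02}), for each edge $J$ of the diagram, $G_J$ equals modulo centres a simply connected finite group $X_J$ of Lie type with its standard root groups. The type is $A_2$, $B_2$, $G_2$, ${}^2A_3$, ${}^2A_4$, ${}^3D_4$ or ${}^2F_4$. The rank $1$ subgroups $X_s$ are groups $SL_2(q)$, $SU_3(q)$ or ${}^2B_2(q)$, and as the diagram is connected, all have the same characteristic $p$. For a non-edge $J=\{s,t\}$ put $X_J=X_s\times X_t$. We use three standard facts (cf.\ \cite{St68}).
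\begin{enumerate}[label=(\alph*)]
\item An automorphism of $X_s/Z(X_s)$ that preserves both root groups is a product of a diagonal and a field automorphism.
\item Any pair of diagonal automorphisms of $X_s$ and $X_t$ extends to $X_{\{s,t\}}$.
\item The torus of $X_{\{s,t\}}$ is the direct product of those of $X_s$ and $X_t$, and it acts by diagonal automorphisms.
\end{enumerate}
For the four solvable groups $SL_2(2)$, $SL_2(3)$, $SU_3(2)$ and ${}^2B_2(2)$, statement (a) is read off from the automorphism groups $\mathrm{Sym}(3)$, $\mathrm{Sym}(4)$, $AGL_2(3)$ and $AGL_1(5)$ of their central quotients. By (a), the foundation is given by embeddings $X_s\to X_J$ that are standard up to diagonal and field automorphisms.

Choose $e$ such that $\FF_{p^e}$ contains all fields involved, and a prime $l>3$ not dividing $e$. Replace each group $X=X(q)$ by $X'=\bigcup_iX(q^{l^i})$. Extend the embeddings, keeping the coefficients of the diagonal automorphisms and writing the field automorphisms as powers of $x\mapsto x^p$. This gives a foundation with infinite root groups, for which (b) and (c) still hold. The map $\sigma\colon x\mapsto x^{p^e}$ acts on it, and the fixed points of $\sigma$ in the root groups are the original root groups.

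Let $D_s$ be the abelian group of diagonal automorphisms of $X_s'$, and put $H=\left(\prod_sD_s\right)\rtimes\langle\sigma\rangle$. By (b), $H$ acts on all $X_J'$. The torus of $X_s'$ maps to $\prod_rD_r$ through its actions in the groups $X'_{\{s,r\}}$. By (c), these maps combine to homomorphisms $\iota$ as in Lemma~\ref{lem:torus}. So we obtain groups $L_J$ with common torus $H$.

The spherical rank $3$ restrictions of the new foundation are integrable. The reducible ones are integrated by direct products. An irreducible one has $m_{rs}=3$, $m_{st}\in\{3,4\}$ and $m_{rt}=2$. All diagonal and field automorphisms of $X_s'$ extend to the group $X'_{\{r,s\}}$ of type $A_2$, so we may take the embeddings to be standard. The restriction is then integrated by a group of type $A_3$, $B_3$, $C_3$, ${}^2D_4$, ${}^2A_5$ or ${}^2A_6$.

Proposition~\ref{prop:amalgam} now gives an RGD-system with root groups $U_\alpha'$ whose torus contains $\sigma$. Let $U_\alpha$ be the centralizer of $\sigma$ in $U'_\alpha$, and let $G$ be the group these generate. Uniqueness of factorization gives (RGD1). For $u\in U_s^*$, the elements $u',u''$ commute with $\sigma$ by (R1). This gives (RGD2), and hence (RGD0). Axiom (RGD3) is inherited and (RGD4) is trivial. The rank $2$ subgroups of $G$ are central quotients of the $X_J$, so $G$ integrates the original foundation.
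\end{proof}

\begin{remark}\label{rem:geometric}
Tits stated his conjecture for Moufang polygons glued along the panels of a base chamber, and called such a foundation integrable if it occurs in a twin building (see \cite{Bi23}). We may assume that the diagram is connected of rank at least $3$. Choose a second chamber in each of these panels, and in each polygon an apartment through the chosen chambers. The groups generated by the root groups of the polygons, together with direct products for the non-edges, form a foundation in our sense. If it is integrable, then the twin building of the RGD-system realizes the geometric foundation.

For finite panels our proof needs no rank $3$ hypothesis. For infinite panels, a twin building realizing an irreducible rank $3$ restriction is Moufang (\cite{MR95}, \cite[Section~8.3]{AB08}), and it has a twin apartment containing the chosen apartments \cite[Section~2]{Bi23}. It therefore provides the group $G_K$ used above. So Theorem~\ref{thm:C} also holds in the geometric formulation.
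\end{remark}

\end{document}
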